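\documentclass[reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{org}{Organization}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{quest}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ish}{I^\sharp}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bG}{\mathbf{\Gamma}}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\hfk}{\widehat{HFK}}
\newcommand{\half}{\tfrac12}
\DeclareMathOperator{\rk}{rank}

\begin{document}

\title{Instanton $2$-torsion and band twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

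\begin{abstract}
We show that every nontrivial knot $K\subset S^3$ has $2$-torsion in its unreduced singular instanton homology $I^\sharp(S^3,K;\mathbb{Z})$. This removes the fiberedness assumption from a theorem of Bhat--Li--Ye. The result extends to null-homologous knots of genus $g$ with irreducible exterior in any closed $3$-manifold $Y$ with $b_1(Y)<2g$, and it comes with a sharp lower bound on the amount of torsion. The main technical result is a rank inequality for the first differentials on instanton knot homology, obtained by twisting a band of a Seifert surface. The same argument in Heegaard Floer theory proves Sivek's conjecture that $\dim\widehat{HFK}(K,g-1)\ge\dim\widehat{HFK}(K,g)$ for all nontrivial knots in $S^3$.
\end{abstract}
\maketitle

\section{Introduction}

To a knot $K$ in a closed, connected, oriented $3$-manifold $Y$, Kronheimer--Mrowka \cite{KM11} associate a finitely generated abelian group $\ish(Y,K;\Z)$, the unreduced singular instanton homology. For $Y=S^3$ it is the limit of a spectral sequence starting at the Khovanov homology of the mirror knot. Shumakovitch \cite{Shu} conjectured that the unknot is the only knot whose Khovanov homology has no $2$-torsion, and Bhat--Li--Ye raised the instanton counterpart.

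\begin{quest}[{\cite[Question 1.1]{BLY}}]\label{qu}
If $K$ is a nontrivial knot in $S^3$, or in another $3$-manifold $Y$, must $\ish(Y,K;\Z)$ contain an element of order two?
\end{quest}

They gave a positive answer for null-homologous fibered knots of genus $g>0$ in $Y\not\cong\#^{2g}S^1\times S^2$ \cite[Theorem 1.2]{BLY}. In this paper we answer the question for all knots in $S^3$, and for many other knots.

\begin{thm}\label{thm: main}
Let $K\subset Y$ be a null-homologous knot of genus $g>0$ with irreducible exterior. If $b_1(Y)<2g$, then $\ish(Y,K;\Z)$ has $2$-torsion. In particular, $\ish(S^3,K;\Z)$ has $2$-torsion for every nontrivial knot $K\subset S^3$.
\end{thm}

We prove a stronger statement under a weaker hypothesis. From now on, $K\subset Y$ is a null-homologous knot with irreducible exterior, and $F$ is a Seifert surface of minimal genus $g>0$. The hypothesis is
\begin{equation}\label{eq: star}
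H_1(F;\Q)\to H_1(Y;\Q)\ \text{ is not injective.}\tag{$*$}
\end{equation}
It holds whenever $b_1(Y)<2g$. Write $KHI(Y,K,i)$ for instanton knot homology in the Alexander grading $i$ defined by $F$. Let $t(Y,K)$ be the number of summands of even order in the primary decomposition of the torsion of $\ish(Y,K;\Z)$.

\begin{thm}\label{thm: count}
If \eqref{eq: star} holds, then
\[
t(Y,K)\ge\begin{cases}\dim KHI(Y,K,g)&\text{if }g=1,\\ 2\dim KHI(Y,K,g)&\text{if }g\ge2.\end{cases}
\]
\end{thm}

The sutured complement of $F$ is taut, so $KHI(Y,K,g)\neq0$ by \cite[\S7]{KM10}. Hence Theorem \ref{thm: count} implies Theorem \ref{thm: main}. Both bounds are attained, since $t=1$ for $T(2,3)$ and $t=2$ for $T(2,5)$ by the computation recalled in \cite[\S1]{BLY}.

\begin{cor}
A knot $K\subset S^3$ has $t(S^3,K)=0$ exactly when it is the unknot, and $t(S^3,K)=1$ exactly when it is a trefoil.
\end{cor}
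\begin{proof}
The unknot has $t=0$ and the trefoils have $t=1$. By Theorem \ref{thm: count}, a nontrivial knot with $t\le1$ has $g=1$ and $\dim KHI(S^3,K,1)=1$. It is then fibered \cite[Proposition 4.1]{KM10b}, so it is a trefoil or the figure-eight knot. For the figure-eight knot, $\dim\ish\ge10$ over $\F_2$ by \eqref{eq: F2} below, while $\dim\ish\le\dim Kh=6$ over $\C$. Thus it has $t\ge2$.
\end{proof}

\begin{rem}
Apart from fibered knots, the existence of $2$-torsion was known for quasi-alternating knots, for knots in $S^3$ of unknotting number one, for genus-one knots in $S^3$ with nontrivial Alexander polynomial, and for dual knots of $1$-surgeries on nontrivial knots in $S^3$; see Li--Ye \cite{LY24} and \cite[\S1]{BLY}.
\end{rem}

\begin{rem}
We do not settle Question \ref{qu} when \eqref{eq: star} fails. A fibered knot fails \eqref{eq: star} precisely when its monodromy acts trivially on $H_1(F)$, so that case of \cite[Theorem 1.2]{BLY} is not contained in our results.

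Irreducibility is a mild restriction. If $K\subset Y_0$, then excision \cite[\S5]{KM11} gives $\ish(Y_0\#Y_1,K)\cong\ish(Y_0,K)\otimes\ish(Y_1)$ over any field. Hence $2$-torsion persists whenever $\ish(Y_1;\F_2)\ne0$, which is true if $b_1(Y_1)=0$ \cite[Corollary 1.4]{Sca}. In particular, every null-homologous knot of positive genus in a rational homology sphere has $2$-torsion.
\end{rem}

\subsection{Sketch of the proof}

We start from the reduction in \cite{BLY}. Li--Ye defined differentials $d_+$ and $d_-$ on instanton knot homology, of Alexander degrees $+1$ and $-1$. We recall them in \S\ref{sec: knot}. They act on $KHI(-Y,K)$, and their transposes are the maps $d_1^\pm$ of \cite{BLY}. By \cite[(1.1), (1.2) and Theorem 1.4]{BLY},
\begin{align}
\dim\ish(Y,K;\F_2)&\ge2\dim KHI(Y,K),\label{eq: F2}\\
\dim\ish(Y,K;\C)&=2\dim KHI(Y,K)-2\rk(d_++d_-).\notag
\end{align}
The left-hand sides differ by $2t(Y,K)$, so
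\begin{equation}\label{eq: t}
t(Y,K)\ge\rk(d_++d_-).
\end{equation}
Let $r_+$ be the rank of $d_+$ from grading $g-1$ to grading $g$. Let $r_-$ be the rank of $d_-$ from grading $g$ to grading $g-1$. Our main technical result bounds their sum.

\begin{thm}\label{thm: rank}
If \eqref{eq: star} holds, then $r_++r_-\ge\dim KHI(Y,K,g)$.
\end{thm}

Some hypothesis is needed, since $d_\pm=0$ for the Borromean knot in $\#^2S^1\times S^2$; see \cite[Remark 1.14]{BLY}.

To prove the theorem, choose a band of $F$. Let $V_k$ be the sutured instanton homology of the complement of $F$ after $k$ left-handed full twists are added to this band. Then $V_0$ has dimension $v=\dim KHI(Y,K,g)$, and there are two bypass maps $\phi_\pm:V_k\to V_{k+1}$. We construct a map $\Theta$ on $V_0$ of rank $v-r_+$, which plays the role of multiplication by $U$ on the top summand of $HFK^-$. A Legendrian isotopy shows that, up to scalars,
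\[
L\circ\phi_+=\Theta=L\circ\phi_-
\]
for a single map $L$ on $V_1$. This bounds $\rk\Theta$ in two ways: $\Theta$ factors through $V_0\to V_1$, and it kills the image of a linear combination of the two maps $V_{-1}\to V_0$. Condition \eqref{eq: star} provides a band for which $\phi_+$ and $\phi_-$ have different degrees, so that they cannot cancel in this combination. We add the first bound for $K$ to the second bound for its mirror.

As a byproduct, we obtain information about the next-to-top grading. Its non-vanishing was known for fibered knots \cite[Theorem 1.7]{BS22} and for knots of unknotting number one \cite[Corollary 1.11]{BLY}.

\begin{cor}
If \eqref{eq: star} holds, then $KHI(Y,K,g-1)\neq0$. For every nontrivial knot $K\subset S^3$,
\[\dim KHI(S^3,K,g-1)\ge\dim KHI(S^3,K,g).\]
\end{cor}
\begin{proof}
The first statement holds because $r_++r_->0$. In $S^3$, the maps $d_+$ and $d_-$ commute up to a nonzero scalar \cite[Theorem 6.5]{LY22b}. Since $d_+$ vanishes in grading $g$, so does $d_+d_-$. Hence the summand in grading $g-1$ has dimension at least $r_++r_-$.
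\end{proof}

\subsection{Relation to Heegaard Floer homology}

Write $\hfk(K)$ for the knot Floer homology of $K\subset S^3$ over $\F_2$. The coefficients of $U$ and $V$ in the differential of the knot complex over $\F_2[U,V]$ induce maps $\Phi$ and $\Psi$ on $\hfk(K)$, of Alexander degrees $+1$ and $-1$. They are the counterparts of $d_+$ and $d_-$.

\begin{thm}\label{thm: HF}
Let $K\subset S^3$ be a knot of genus $g>0$. Then
\[
\dim\hfk(K,g-1)\ \ge\ \rk\big(\Phi|_{\hfk(K,g-1)}\big)+\rk\big(\Psi|_{\hfk(K,g)}\big)\ \ge\ \dim\hfk(K,g).
\]
\end{thm}

Baldwin--Vela-Vick asked whether $\hfk(K,g-1)$ is always nonzero, and Sivek proposed the inequality between the two outer terms \cite[Questions 1.12 and 1.13]{BV}. The fibered case was proved in \cite{BV}. The closest earlier result is due to Ni \cite{Ni}, who used the zero surgery formula to prove Sivek's inequality over $\Q$ when $\hfk(K,g)$ lies in a single $\Z/2$ Maslov grading. Further families were treated by Binns--Wan \cite{BW} and Zhu \cite{Zhu}; see \cite[\S1]{Zhu} for a list of known cases. By the symmetry between the gradings $g$ and $-g$, Theorems \ref{thm: rank} and \ref{thm: HF} also show that each of $d_1^+$, $d_1^-$, $\Phi$, $\Psi$ is nonzero for every nontrivial knot in $S^3$. This answers \cite[Question 1.13]{BLY}.

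\begin{rem}
Our factorization of $\Theta$ resembles the factorization of $U$ through crossing change maps, used by Alishahi--Eftekhary \cite{AE} to bound the unknotting number. What matters here is that there are two such factorizations, and that a grading on the complement of $F$ tells them apart.
\end{rem}

\begin{org}
In \S\ref{sec: strategy} we reduce Theorems \ref{thm: count} and \ref{thm: rank} to Proposition \ref{prop: key}. In \S\ref{sec: topology} we construct the gluing map in that proposition, and in \S\ref{sec: factor} we prove the factorization. In \S\ref{sec: HF} we prove Theorem \ref{thm: HF}.
\end{org}

\section{Strategy of the proofs}\label{sec: strategy}

\subsection{Sutured instanton homology}\label{sec: facts}

For a balanced sutured manifold $(M,\ga)$, put $\bS(M,\ga)=SHI(-M,-\ga)$. This is a finite-dimensional complex vector space \cite{KM10}. Maps between these spaces are defined up to nonzero scalars, and $\doteq$ denotes equality up to such a scalar. We use the following known properties.

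\begin{itemize}
\item[(S1)] \emph{Gluing maps} \cite{BS15,BS16,Li18}. A diffeomorphism of sutured manifolds induces an isomorphism, which depends only on its isotopy class. Suppose $M\subset\operatorname{int}M'$, and $M'\setminus\operatorname{int}M$ is connected and carries a contact structure with convex boundary and dividing set $\ga\cup\ga'$. Then there is a gluing map $\bS(M,\ga)\to\bS(M',\ga')$. These maps are natural under diffeomorphisms and compatible with composition. An invariant collar induces the identity, and we omit such collars from the notation. A contact $1$-handle induces an isomorphism.

\item[(S2)] \emph{Bypass triangles} \cite[Theorem 1.20]{BS22}. The gluing maps of the three bypasses in a bypass triangle form an exact triangle.

\item[(S3)] \emph{Gradings} \cite{Li19,GL}, \cite[Theorem 2.21]{LY20}. Let $S\subset M$ be a properly embedded oriented surface such that $\partial S$ is transverse to $\ga$ and each of its components meets $\ga$. Put $i_S=\frac14|S\cap\ga|-\frac12\chi(S)$. Then $S$ induces a grading of $\bS(M,\ga)$ by $i_S+\Z$, with the half-integer convention of \cite[\S2.2]{LY22a}.
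\begin{itemize}
\item[(a)] The grading is supported in $[-i_S,i_S]$. The two extremal summands are isomorphic to $\bS$ of the sutured manifolds obtained by decomposing along $S$ and along $-S$.
\item[(b)] A bypass map whose attaching arc misses $S$ preserves the grading.
\item[(c)] A \emph{stabilization} of $S$ is an isotopy creating a bigon between $\partial S$ and $\ga$. Its sign records whether the two sides of the bigon are coherently oriented. Stabilizations of one sign shift the grading by $\half$, and those of the other sign by $-\half$ \cite[Proposition 4.17]{Wang}.
\end{itemize}

\item[(S4)] \emph{Orientation reversal} (see \cite[Remark 2.2]{BLY}). The dimension of $\bS(M,\ga)$ is unchanged if the orientation of $M$ or of $\ga$ is reversed.

\item[(S5)] \emph{Vanishing}. If a non-separating curve in $\partial M$ misses $\ga$ and bounds a disk in $M$, then $\bS(M,\ga)=0$. This is the adjunction inequality \cite[Proposition 7.5]{KM10}, applied after compressing the distinguished surface of a closure.
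\end{itemize}

\subsection{Twisting the suture}\label{sec: twist}

The constructions in this subsection follow Li--Ye \cite[\S3]{LY20}. Let $\beta\subset\partial M$ be a simple closed curve meeting $\ga$ transversely in two points. An annular neighborhood $A$ of $\beta$ meets $\ga$ in two oppositely oriented arcs. Regard $A=S^1\times I$ as the side of a tube $D^2\times I$ glued to $M$. For $k\in\Z$, let $\ga_k$ be obtained from $\ga$ by giving the two arcs $k$ left-handed full twists about the core of the tube.

After an isotopy, the arcs of $\ga_k$ make several right-handed turns inside a thinner annulus $A'\subset A$. A segment of $\{\mathrm{pt}\}\times I$ in $A'$ joining three consecutive strands is a bypass arc. There are two types, according to which arc of $\ga_k\cap A$ contains the middle strand. Both bypasses change $\ga_k$ to $\ga_{k+1}$, and (S2) gives exact triangles
\begin{equation}\label{eq: twist triangle}
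\bS(M,\ga_k)\xrightarrow{\phi^k_\pm}\bS(M,\ga_{k+1})\to\bS(M,\ga_\pm)\to\bS(M,\ga_k).
\end{equation}
Here $\ga_+$ and $\ga_-$ are the two oriented sutures which agree with $\ga$ outside $A$ and meet $A$ in a core circle and two boundary-parallel arcs. Suppose the tube is a standard neighborhood of a Legendrian arc. Then the two bypass layers are the regions between this tube and standard neighborhoods of the two Legendrian stabilizations of the arc; see \cite{EH,EVZ}.

Bypass arcs of the two types can be placed in disjoint parallel annuli, so (S1) gives
\begin{equation}\label{eq: commute}
\phi_+^{k+1}\circ\phi_-^k\doteq\phi_-^{k+1}\circ\phi_+^k.
\end{equation}

Let $(M_\beta,\ga_\beta)$ be the result of attaching a contact $2$-handle to $(M,\ga)$ along $\beta$, and let $C_\beta$ be its gluing map. The surgery triangle for a push-off of $\beta$ is an exact triangle
\begin{equation}\label{eq: handle triangle}
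\bS(M,\ga_{-1})\to\bS(M,\ga)\xrightarrow{C_\beta}\bS(M_\beta,\ga_\beta)\to\bS(M,\ga_{-1});
\end{equation}
see \cite[\S3.3]{BS16}, \cite[Lemma 3.21]{LY20} and the proof of \cite[Proposition 2.1]{BLY}. Its maps come from surgeries near $\beta$, so they preserve the grading of any surface disjoint from $\beta$.

The degree computation in the next lemma is the one behind \cite[Lemma 3.18]{LY20}. We include it because we need it for $k=-1$.

\begin{lem}\label{lem: degree}
Suppose $[\beta]\ne0$ in $H_1(M;\Q)$. Then for all $k\in\Z$ and $c\in\C^\times$,
\[\rk(\phi^k_+-c\,\phi^k_-)\ge\max\{\rk\phi^k_+,\rk\phi^k_-\}.\]
\end{lem}
\begin{proof}
By Lefschetz duality, there is a properly embedded oriented surface $S$ with $\partial S\cdot\beta\ne0$. We may assume that it is as in (S3), and that $\partial S\cap A'$ consists of segments in the $I$-direction which miss both bypass arcs.

Perform either bypass move. The arc of $\ga_k\cap A'$ containing the two outer strands loses one turn. The arc containing the middle strand also loses one turn, and it acquires a zigzag whose backward segment crosses each segment of $\partial S\cap A'$ once. By (S3b), the bypass map preserves the grading as long as the zigzag is kept. Straightening the zigzag yields $\ga_{k+1}$ and undoes one stabilization of $S$ on each segment of $\partial S\cap A'$.

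The sign of such a stabilization changes if the segment is reversed, so the signed number of stabilizations is $\pm\,\partial S\cdot\beta$. The pictures for the two bypasses differ by a translation along $I$ which exchanges the two arcs of the suture. These arcs are oppositely oriented, so the two signed numbers are opposite. By (S3c), the maps $\phi^k_+$ and $\phi_-^k$ are homogeneous, and their degrees differ by $|\partial S\cdot\beta|\ne0$.

Say $\phi_+^k$ has the larger degree. If $x\in\ker(\phi_+^k-c\phi_-^k)$, then the highest homogeneous component of $x$ lies in $\ker\phi^k_+$, and the lowest lies in $\ker\phi_-^k$. Passing to associated graded spaces gives $\dim\ker(\phi_+^k-c\phi_-^k)\le\dim\ker\phi^k_\pm$.
\end{proof}

\begin{lem}\label{lem: mirror}
Let $\bar\phi^k_\pm$ be the maps associated with $(-M,\ga)$ and $\beta$. The ranks of $\bar\phi^{-1}_+$ and $\bar\phi^{-1}_-$ are, in some order, the ranks of $\phi^0_+$ and $\phi^0_-$.
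\end{lem}
\begin{proof}
Reversing the orientation exchanges left-handed and right-handed twists. Hence the two triangles \eqref{eq: twist triangle} for $-M$ with $k=-1$ involve the sutures $\ga_1,\ga_0,\ga_\pm$, as do those for $M$ with $k=0$. In an exact triangle $P\to Q\to R\to P$, the first map has rank $\half(\dim P+\dim Q-\dim R)$. Now apply (S4).
\end{proof}

\subsection{Triangles for the knot exterior}\label{sec: knot}

Let $X$ be the exterior of $K$. Let $\Ga_\mu$ be a pair of meridional sutures, and let $\Ga_n$ be a pair of sutures of slope $-n$ in the Seifert framing. Put $\bG_\bullet=\bS(X,\Ga_\bullet)$, and write $(\bG_\bullet,i)$ for the summands of the grading defined by $F$. Thus $\bG_\mu=KHI(-Y,K)$. We recall the following from \cite[\S2.2]{LY22a}.

We have $(\bG_\mu,i)=0$ for $|i|>g$, and $(\bG_n,i)=0$ for $|i|>g+\frac{|n|-1}2$. For each $n\in\Z$ there are exact triangles
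\begin{equation}\label{eq: knot triangle}
(\bG_n,i\pm\half)\xrightarrow{\psi^n_{\pm,n+1}}(\bG_{n+1},i)\xrightarrow{\psi^{n+1}_{\pm,\mu}}(\bG_\mu,i\mp\tfrac n2)\xrightarrow{\psi^\mu_{\pm,n}}(\bG_n,i\pm\half).
\end{equation}
They are the triangles \eqref{eq: twist triangle} with $\beta$ a meridian. The relations
\[\psi^{n+1}_{\pm,\mu}\circ\psi^n_{\mp,n+1}\doteq\psi^n_{\pm,\mu},\qquad \psi^n_{\mp,n+1}\circ\psi^\mu_{\pm,n}\doteq\psi^\mu_{\pm,n+1}\]
show that $d_\pm=\psi^n_{\pm,\mu}\circ\psi^\mu_{\pm,n}$ is independent of $n$ up to a scalar.

Let $\bar K$ denote the mirror knot $K\subset-Y$. The graded form of (S4) says that $\dim(\bG_\bullet,i)=\dim(\bG_\bullet,-i)$, and that $\bG_n$ and $\bG_\mu$ for $\bar K$ have the same graded dimensions as $\bG_{-n}$ and $\bG_\mu$ for $K$.

Put $v=\dim(\bG_\mu,g)$ and $w=\dim(\bG_\mu,g-1)$, and define
\[\mathcal U=\psi^3_{-,4}\circ\psi^2_{+,3}\doteq\psi^3_{+,4}\circ\psi^2_{-,3}:\bG_2\to\bG_4.\]

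\begin{lem}\label{lem: rho}
The two extremal summands $(\bG_2,\pm(g+\half))$ have dimension $v$, and $\mathcal U$ has the same rank $\rho(K)$ on both. Moreover,
\[\rho(K)=v-r_+\qquad\text{and}\qquad\rho(\bar K)=v-r_-.\]
The maps $d_-:(\bG_\mu,1-g)\to(\bG_\mu,-g)$ and $d_+:(\bG_\mu,-g)\to(\bG_\mu,1-g)$ have ranks $r_+$ and $r_-$, respectively.
\end{lem}
\begin{proof}
Denote the triangle \eqref{eq: knot triangle} by $(\pm,n,i)$. Since $(\bG_1,g+1)=0$, the triangle $(+,1,g+\half)$ shows that $\psi^2_{+,\mu}:(\bG_2,g+\half)\to(\bG_\mu,g)$ is an isomorphism. Hence $\psi^\mu_{+,2}$ has rank $r_+$ on $(\bG_\mu,g-1)$. By $(+,2,g)$, the map $\psi^2_{+,3}$ has rank $v-r_+$ on $(\bG_2,g+\half)$, and
\[\dim(\bG_3,g)=v+w-2r_+.\]
By $(-,3,g+\half)$, the map $\psi^3_{-,4}$ is injective on $(\bG_3,g)$. So $\mathcal U$ has rank $v-r_+$ on $(\bG_2,g+\half)$.

Next, $(-,-2,g+1)$ shows that $\psi^\mu_{-,-2}:(\bG_\mu,g)\to(\bG_{-2},g+\half)$ is an isomorphism. Hence $\psi^{-2}_{-,\mu}$ has rank $r_-$ on $(\bG_{-2},g+\half)$, and $(-,-3,g+\half)$ gives
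\[\dim(\bG_{-3},g)=v+w-2r_-.\]
Comparing the two formulas, we see that mirroring exchanges $r_+$ and $r_-$.

The same computations apply with the signs $\pm$ exchanged and all gradings negated. The dimensions do not change, so neither do the ranks. This gives the remaining statements.
\end{proof}

\subsection{Proofs of the main results}\label{sec: proofs}

For a compact connected oriented surface $R\subset Y$ with boundary, let $N(R)=R\times[-\epsilon,\epsilon]$ be a thin product neighborhood. Let $Y(R)$ be its complement, with suture $\partial R\times\{0\}$. A properly embedded arc $a\subset R$ gives a disk $a\times[-\epsilon,\epsilon]$, whose boundary $\beta_a$ meets the suture twice. Twisting the suture along $\beta_a$ amounts to twisting the band of $R$ with cocore $a$. By (S3a), $\dim\bS(Y(F))=v$.

The next two sections prove the following statement, which does not require \eqref{eq: star}.

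\begin{prop}\label{prop: key}
Let $a\subset F$ be a non-separating properly embedded arc. Put $(M,\ga)=Y(F)$ and $\beta=\beta_a$. Then there are linear maps $G:\bS(M,\ga)\to\bG_2$ and $L:\bS(M,\ga_1)\to\bG_4$ such that
\begin{enumerate}
\item $G$ is an isomorphism onto an extremal summand of $\bG_2$;
\item $L\circ\phi_+^0\doteq\mathcal U\circ G\doteq L\circ\phi^0_-$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm: rank}]
By \eqref{eq: star}, some nonzero class $z\in H_1(F;\Q)$ vanishes in $H_1(Y;\Q)$. Choose a properly embedded arc $a\subset F$ with $a\cdot z\neq0$. It is non-separating. We claim that $[\beta_a]\ne0$ in $H_1(M;\Q)$. Otherwise the disk $a\times[-\epsilon,\epsilon]$ and a rational $2$-chain in $M$ would form a $2$-cycle in $Y$ whose intersection number with $z$ is $\pm\,a\cdot z\ne0$. This is impossible, since $z$ bounds in $Y$.

Let $\Theta=\mathcal U\circ G$. By Proposition \ref{prop: key}(1), $\rk\Theta=\rho(K)$. Part (2) gives
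\begin{equation}\label{eq: first bound}
\rho(K)\le\rk\phi^0_+.
\end{equation}
Part (2) and \eqref{eq: commute} also give
\[
\Theta\circ\phi_+^{-1}\doteq L\circ\phi^0_-\circ\phi_+^{-1}\doteq L\circ\phi^0_+\circ\phi_-^{-1}\doteq\Theta\circ\phi_-^{-1},
\]
where the superscript $-1$ is the index $k$. So $\Theta$ vanishes on the image of $\phi_+^{-1}-c\,\phi_-^{-1}$ for some $c\in\C^\times$. By Lemma \ref{lem: degree},
\[\rho(K)\le v-\max\{\rk\phi_+^{-1},\rk\phi_-^{-1}\}.\]
Apply this inequality to $\bar K$ with the same surface and arc. By Lemma \ref{lem: mirror}, we get $\rho(\bar K)\le v-\rk\phi^0_+$. Adding \eqref{eq: first bound}, we obtain
\begin{equation}\label{eq: sum}
\rho(K)+\rho(\bar K)\le v.
\end{equation}
By Lemma \ref{lem: rho}, this says $r_++r_-\ge v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: count}]
Write $\bG_\mu=E\oplus O$, where $E$ consists of the gradings congruent to $g$ modulo $2$ and $O$ of the others. The map $\delta=d_++d_-$ sends $E$ to $O$ and $O$ to $E$, so $\rk\delta=\rk\delta|_E+\rk\delta|_O$.

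By Lemma \ref{lem: rho}, $\delta$ has rank $r_-$ on each of $(\bG_\mu,\pm g)$, with image in grading $\pm(g-1)$. Likewise, the component of $\delta$ with target $(\bG_\mu,\pm g)$ has rank $r_+$, and it is supported on the grading $\pm(g-1)$. Hence $\rk\delta|_E\ge r_-$ and $\rk\delta|_O\ge r_+$. If $g\ge2$, the gradings $g-1$ and $1-g$ are distinct, and both bounds double. The result now follows from \eqref{eq: t} and Theorem \ref{thm: rank}.
\end{proof}

\section{Topology of the gluing map}\label{sec: topology}

In this section we build $(X,\Ga_2)$ from $Y(F)$ by contact handles and prove Proposition \ref{prop: key}(1). The construction is a handle decomposition of the convex gluing of Honda--Kazez--Mati\'c \cite{HKM08}. The use of surgery triangles and adjunction to control an extremal summand is modeled on the treatment of fibered knots by Baldwin--Sivek \cite{BS22}.

\subsection{A ribbon containing the knot}\label{sec: ribbon}

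Put $m=2g+1$, and view $F$ as the double cover of a disk branched at $m$ points. Join the branch points to the boundary by disjoint segments. Their preimages are non-separating arcs $a_1,\dots,a_m$, which cut $F$ into two disks. We can number the arcs and choose points $p,p'\in K$, one on the boundary of each disk, so that the oriented boundary $K=\partial F$ meets them in the cyclic order
\begin{equation}\label{eq: order}
p,\ a_1,\dots,a_m,\ p',\ a_1,\dots,a_m.
\end{equation}
Any two non-separating arcs are related by an orientation-preserving diffeomorphism of $F$, so we may assume $a_1=a$.

Enlarge $F$ by an outer collar to a surface $\hat F$, and extend $a$ across the collar to an arc $\hat a$. We identify $(F,a)$ with $(\hat F,\hat a)$ when forming $Y(F)$ and $\beta_a$. Take a regular neighborhood of $K\cup a_1\cup\dots\cup a_m$ in $\hat F$, and insert a left-handed full twist about $K$ at each of $p$ and $p'$. Call the resulting surface $R$. It consists of an annulus with core $K$ and framing $-2$, together with $m$ bands. It contains $\hat a$ as a properly embedded arc.

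\begin{lem}\label{lem: one handles}
$Y(R)$ is obtained from $Y(F)$ by attaching two contact $1$-handles away from $\beta_a$, and $\beta_a$ becomes $\beta_{\hat a}$.
\end{lem}
\begin{proof}
Let $F'$ be obtained from $R$ by deleting the two twisted pieces of the annulus. It is $\hat F$ with two half-disks removed, both disjoint from $\hat a$. So $F'$ is isotopic to $\hat F$ by an isotopy fixed near $\hat a$.

The surface $R$ is a boundary connected sum of $F'$ with two Hopf bands, whose cores are parallel to the boundaries of the two disks of $F\setminus\bigcup a_i$. Each of these disks gives a disk in $Y(R)$ which misses $\beta_{\hat a}$ and whose boundary crosses the suture twice, at the twist. Decomposing along these two product disks removes the Hopf bands and yields $Y(F')$. A product disk decomposition is the inverse of a contact $1$-handle attachment.
\end{proof}

For $1\le k\le m+1$, let $R_k\subset R$ be the union of the annulus and the bands along $a_k,\dots,a_m$. Thus $R_1=R$ and $Y(R_{m+1})=(X,\Ga_2)$. Give $N(R)$ the tight contact structure obtained from a standard Legendrian neighborhood $N(K)$ with dividing set $\Ga_2$ by attaching a contact $1$-handle along each band. Its dividing set is $\partial R$.

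Seen from the complement, these handles are contact $2$-handles. Namely, $Y(R_{k+1})$ is obtained from $Y(R_k)$ by attaching a contact $2$-handle along the meridian $\alpha_k$ of the $k$-th band. The gluing map of $N(R)\setminus N(K)$ is therefore
\[G_R=C_{\alpha_m}\circ\dots\circ C_{\alpha_1}:\bS(Y(R))\to\bG_2.\]

\subsection{The extremal summand}

\begin{prop}\label{prop: extremal}
The map $G_R$ is an isomorphism onto an extremal summand of $\bG_2$.
\end{prop}
\begin{proof}
Take a positively oriented product neighborhood $\hat F\times[-2,2]$, much thicker than $N(R)$. We draw $N(K)$ as a round tube and the thickened bands as thinner tubes. Let $\Sigma$ be the part of
\[(K\times[0,1])\cup(F\times\{1\})\]
outside $N(K)$. We call its first piece the \emph{wall}. The surface $\Sigma$ is isotopic to $F$ in $X$. It is properly embedded in every $Y(R_k)$ and misses every $\alpha_k$. It meets the suture in four points, two at each twist. So it induces gradings with $i_\Sigma=g+\half$ on all terms of the triangles \eqref{eq: handle triangle} for the curves $\alpha_k$:
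\begin{equation}\label{eq: band triangle}
\bS(Y(R_k'))\to\bS(Y(R_k))\xrightarrow{C_{\alpha_k}}\bS(Y(R_{k+1}))\to\bS(Y(R_k')).
\end{equation}
Here $R'_k$ is $R_k$ with a right-handed full twist in the $k$-th band.

Orient $\Sigma$ so that, after decomposing along it, the side of $\Sigma$ facing $F$ and the upper face of $N(R_k)$ lie in regions of opposite signs. This singles out one of the gradings $\pm(g+\half)$, the same for all $k$. Call it $i_0$. We claim that $\bS(Y(R_k'))$ vanishes in grading $i_0$.

First decompose $Y(R_k)$ along $\Sigma$. The rectangle $a_k\times[0,1]$ gives a disk in the decomposed manifold. Its boundary $\ell$ runs along the top of the $k$-th band, up the wall, back along the underside of $F\times\{1\}$, and down the wall. The curve $\ell$ meets $\alpha_k$ once, so it is non-separating. By our choice of orientation, the new suture runs along the inner base of the wall, and $\ell$ meets the suture exactly twice, once near each foot of the band.

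Near either foot, choose positively oriented coordinates in which $K$ is the oriented $x$-axis, $F=\{y\ge0,z=0\}$, the wall lies in $\{y=0,z>0\}$, and $a_k$ is the positive $y$-axis. By \eqref{eq: order}, one of the twists at $p,p'$ lies on the side $x<0$, and no other band of $R_k$ is attached in between. This twist is left-handed. So, as $x$ decreases, the inner edge of the annulus rises on $\partial N(K)$ until it reaches the wall.

The suture of the decomposed manifold therefore contains the following arc. It comes from $x>0$ along the base of the wall and crosses $\ell$. It turns back at the twist and returns along the inner edge of the annulus. It then leaves along the edge of the $k$-th band on the side $x<0$. Looking from above in the direction of increasing $y$, this arc crosses $\ell$ from right to left and then follows the left edge of the band.

Now pass to $R'_k$ by inserting a right-handed half twist in the band near each foot. In such a half twist, the left edge crosses over the top of the band from left to right. This new crossing with $\ell$ and the previous one are the corners of a bigon. The two bigons, one at each foot, account for all four intersections of $\ell$ with the twisted suture. So $\ell$ can be isotoped off the suture, and the claim follows from (S3a) and (S5).

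By \eqref{eq: band triangle}, each $C_{\alpha_k}$ is an isomorphism in grading $i_0$. Hence the image of $G_R$ contains $(\bG_2,i_0)$, which has dimension $v$ by Lemma \ref{lem: rho}. The domain of $G_R$ also has dimension $v$, by Lemma \ref{lem: one handles} and (S1).
\end{proof}

\section{The factorization}\label{sec: factor}

\subsection{A Legendrian isotopy}

Let $B$ be a standard neighborhood of a segment $e$ of the $x$-axis in $(\mathbb R^3,\ker(dz-y\,dx))$. Let $T\subset B$ be the Legendrian tangle whose front consists of two horizontal strands. Let $T'$ have the same endpoints and a front with two crossings and no cusps. Thus $T'$ is a right-handed full twist.

Let $e_\pm$ be the two stabilizations of $e$, and let $B_\pm\subset B$ be standard neighborhoods of them which agree with $B$ near the ends. Let $j_\pm:B\to B_\pm$ be the contactomorphisms used to form Legendrian satellites \cite{NT}. They are the identity near the ends. The following is a standard relation for satellites of stabilized knots; compare \cite{NT,EV}.

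\begin{lem}\label{lem: front}
The tangle $j_\pm(T')$ is Legendrian isotopic in $B$, relative to its ends, to the tangle obtained from $T$ by adding to each strand a zigzag of the same shape as that of $e_\pm$.
\end{lem}
\begin{proof}
The front of $j_\pm(T)$ consists of two vertical translates of the zigzag $e_\pm$. They cross once near the pair of right cusps and once near the pair of left cusps. The front of $j_\pm(T')$ has two more crossings. Place one just before the zigzag and one just after it.

At the right cusps, the incoming branch of one strand now crosses both branches of the cusp of the other strand, consecutively. A Legendrian Reidemeister II move removes these two crossings. In the same way, at the left cusps an outgoing branch crosses both branches of the other cusp, and a second such move removes the remaining two crossings. We are left with two disjoint embedded fronts, each with one zigzag of the original shape.
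\end{proof}

\subsection{Comparing the gluing maps}

In this subsection, put $H=N(R)$, $(M,\ga)=Y(R)$ and $\beta=\beta_{\hat a}$. The disk $D=\hat a\times[-\epsilon,\epsilon]\subset H$ has boundary $\beta$. It meets the Legendrian knot $K$ in two points of opposite signs.

\begin{prop}\label{prop: factor}
There is a map $L_R:\bS(M,\ga_1)\to\bG_4$ with $L_R\circ\phi^0_\pm\doteq\mathcal U\circ G_R$ for both signs.
\end{prop}
\begin{proof}
\emph{Step 1: a model near $D$.} Consider the pair of pants $P=D\setminus N(K)$. Each of its boundary circles meets the dividing set of $\partial(H\setminus N(K))$ twice. Make $P$ convex with Legendrian boundary, and cap it off with two convex meridian disks of $N(K)$. The result is a convex disk in the tight manifold $H$, so its dividing set is a single arc. Hence the dividing set of $P$ consists of three arcs, one joining each pair of boundary circles.

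The same is true for a cross-section of $B\setminus N(T)$. By Giroux flexibility \cite[\S3]{Hon}, we may therefore identify a neighborhood of $D$ in $H$ with $B$, so that $K\cap B=T$ and $B\cap\partial H$ is the annulus $A$ around $\beta$. Below, ``outside $B$'' allows a small collar of $A$ in $M$ to be added to $B$.

\emph{Step 2: factoring through $\phi^0_\pm$.} Let $K'\subset H$ be obtained from $K$ by replacing $T$ with $T'$. Extend $j_\pm$ by the identity to a contactomorphism from $H$ onto $H_\pm=(H\setminus B)\cup B_\pm$, and put $K_\pm=j_\pm(K')$. Let $G_\pm$ be the gluing map of $H\setminus N(K_\pm)$, from $\bS(M,\ga)$ to $\bS$ of the sutured exterior of $K_\pm$.

The region $H\setminus H_\pm$ is a bypass layer from \S\ref{sec: twist}. Collapsing it identifies $Y\setminus H_\pm$ with $(M,\ga_1)$, and we choose labels so that its gluing map is $\phi^0_\pm$. After this collapse, $j_\pm|_{\partial H}$ becomes a diffeomorphism supported in $A$ which takes $\ga$ to $\ga_1$. For both signs, we may therefore take it to be the same Dehn twist $\tau$. So the sutured exteriors of $K_+$ and $K_-$ are both identified, by the identity outside $B$, with
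\[X'=M\cup_\tau(H\setminus N(K')).\]
Let $G':\bS(M,\ga_1)\to\bS(X')$ be the gluing map of $H\setminus N(K')$. By (S1),
\[G_\pm\doteq G'\circ\phi^0_\pm.\]

\emph{Step 3: factoring through $G_R$.} By Lemma \ref{lem: front}, a contact isotopy supported in $B$ takes $K_\pm$ to the knot $K$ with one zigzag on each strand of $T$. The two zigzags have the same shape, and $K$ runs through the strands in opposite directions. So one stabilization is positive and the other is negative, for either sign $\pm$.

The exterior of the stabilized knot is $(X,\Ga_2)$ with one bypass layer of each type attached. Collapsing these layers, we obtain diffeomorphisms of sutured manifolds $f_\pm:X'\to(X,\Ga_4)$, equal to the identity outside $B$, such that
\begin{equation}\label{eq: f}
(f_\pm)_*\circ G'\circ\phi^0_\pm\doteq\mathcal U\circ G_R.
\end{equation}
For both signs, $\Ga_4$ is represented by $\Ga_2$ with one left-handed twist added around each strand of $T$.

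\emph{Step 4: the two identifications agree.} The diffeomorphism $h=f_-\circ f_+^{-1}$ of $(X,\Ga_4)$ is supported in the handlebody $B\setminus N(T)\cong P\times I$. It is the identity on the boundary of this handlebody, except possibly on the two annuli around the strands of $T$. On each annulus it fixes the boundary and preserves the two spanning arcs of the suture. After an isotopy preserving the suture, it is thus the identity on the annuli as well.

A diffeomorphism of a handlebody which fixes the boundary is isotopic to the identity relative to the boundary. Hence $(f_+)_*\doteq(f_-)_*$, and by \eqref{eq: f} we may take $L_R=(f_+)_*\circ G'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: key}]
The two contact $1$-handles in Lemma \ref{lem: one handles} are attached away from $\beta_a$. For each twisting parameter $k$, they induce an isomorphism from the homology of $Y(F)$ with suture $\ga_k$ to that of $Y(R)$ with suture $\ga_k$. By (S1), these isomorphisms commute with $\phi^k_\pm$ up to scalars. Let $G$ and $L$ be their compositions with $G_R$ and $L_R$. Then (1) is Proposition \ref{prop: extremal}, and (2) is Proposition \ref{prop: factor}.
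\end{proof}

\section{The Heegaard Floer case}\label{sec: HF}

\begin{proof}[Proof of Theorem \ref{thm: HF}]
Let $Y=S^3$, and now put $\bS(M,\ga)=SFH(-M,-\ga;\F_2)$ and $v=\dim\hfk(K,g)$. Property (S1) holds by \cite{HKM08,JZ}, and (S2) by \cite{EVZ}. Surfaces define gradings through relative spin$^c$ structures. For these, (S3a) is in \cite{Juh}, and (S4) with its graded form is in \cite{FJR}. A gluing map extends a spin$^c$ structure by that of the contact structure, which gives the grading shifts in \eqref{eq: knot triangle}; see \cite{EVZ}.

Thus Lemmas \ref{lem: mirror} and \ref{lem: rho} and Proposition \ref{prop: factor} hold with the same proofs. Two other steps used instanton results, and we replace them as follows.

First, consider Lemma \ref{lem: degree}. The relative Euler classes of the two bypass layers differ by $\pm2\,\mathrm{PD}[\beta]$, because the rotation numbers of $e_+$ and $e_-$ differ by $2$. So $\phi^k_+$ and $\phi^k_-$ are again homogeneous, with degrees differing by $|\partial S\cdot\beta|$, and the lemma follows.

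Second, consider Proposition \ref{prop: key}(1). Regard $F$ as a convex surface with Legendrian boundary, whose dividing set consists of two arcs cutting off small half-disks at $p$ and $p'$. Legendrian realize the arcs $a_i$. The ribbon of the Legendrian graph $K\cup\bigcup a_i$ is then $R$, and each of the two complementary disks carries one dividing arc. Hence the handles in \S\ref{sec: ribbon} form a handle decomposition of the convex gluing along $F$, and $G$ is its gluing map. The gluing map for a boundary-parallel dividing set is the inclusion of a direct summand; see \cite[Theorem 1.3 and \S6]{HKM08} and \cite[\S6]{HKM09}. The image of $G$ lies in an extremal summand of $\bG_2$, since the relative Euler class is extremal on $F$. Both spaces have dimension $v$, so $G$ is onto this summand.

The proof in \S\ref{sec: proofs} now gives \eqref{eq: sum}, and it remains to identify $\rho$. By \cite[Theorem 1.1]{EVZ}, the direct limit of the spaces $\bG_n$ under the maps $\psi^n_{-,n+1}$ is $HFK^-(\bar K)$ as an Alexander graded module, with $U$ induced by the maps $\psi^n_{+,n+1}$. For $n\ge2$, the triangle \eqref{eq: knot triangle} shows that $\psi^n_{-,n+1}$ is an isomorphism in the top two gradings. So $\rho(K)$ is the rank of $U$ on $HFK^-(\bar K,g)$, and $\rho(\bar K)$ is the rank of $U$ on $HFK^-(K,g)$.

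The exact sequence relating $HFK^-$ and $\hfk$ identifies $HFK^-(K,g)$ with $\hfk(K,g)$. It also identifies the kernel of $U$ on this space with $\Phi(\hfk(K,g-1))$. Therefore
\[\rho(\bar K)=v-\rk\big(\Phi|_{\hfk(K,g-1)}\big).\]
The knot complex of $\bar K$ is dual to that of $K$, and conjugation exchanges $\Phi$ with $\Psi$ while negating the Alexander grading \cite{OS}. So the same formula for the mirror reads
\[\rho(K)=v-\rk\big(\Phi|_{\hfk(K,-g)}\big)=v-\rk\big(\Psi|_{\hfk(K,g)}\big).\]
Now \eqref{eq: sum} is the second inequality of the theorem.

Finally, the coefficient of $UV$ in $\partial^2=0$ gives $\Phi\Psi=\Psi\Phi$ on $\hfk(K)$. Since $\Phi$ vanishes on $\hfk(K,g)$, the space $\Psi(\hfk(K,g))$ lies in the kernel of $\Phi|_{\hfk(K,g-1)}$. This gives the first inequality.
\end{proof}

\end{document}
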